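\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{subsec}[theorem]{}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{myeq}
{\stepcounter{theorem}\begin{equation}\tag{\thetheorem}}{\end{equation}}
\newenvironment{mysubsection}[1]
{\begin{subsec}\upshape\textbf{#1.}}{\end{subsec}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bv}{\bar{v}}
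\newcommand{\two}{\tilde{2}}
\newcommand{\MUb}{MU^{\otimes\bullet+1}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title{Adams Differentials of Linear Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the length of the longest nonzero differential in the first $N$
stems of the mod $2$ Adams spectral sequence of the sphere grows linearly with
$N$. Differentials of linear length occur in a positive proportion of all stems.
The main tool is a transgression theorem for the homotopy spectral sequence of a
cosimplicial $\EE_2$-ring spectrum.
\end{abstract}

\maketitle

\section{Introduction}
\label{cint}

The differential $d_r$ in the homotopy spectral sequence of a (co)simplicial
object measures a failure of coherence of order $r$. Blanc and Meadows describe
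it in these terms in an arbitrary $\infty$-category (see \cite{BM}). In an Adams
spectral sequence it is an $(r+1)$-fold Toda bracket, and also a cohomology
operation of order $r$ (see \cite{CF}). Such descriptions apply to every $r$, but
do not tell us which orders occur in a given example.

We answer this question, up to a constant factor, for the mod $2$ Adams spectral
sequence of the sphere. Let $L(N)$ be the largest $r$ for which a nonzero $d_r$
originates in a stem $n\le N$. Adams' vanishing line \cite{Ad1} gives
$L(N)\le N/2+O(1)$. The earlier lower bounds known to us are logarithmic. Lin
\cite{Lin} has shown that the differential on $h_i^2$, in stem $2^{i+1}-2$, has
length at least $(\frac12-o(1))i$. Differentials of logarithmic length also arise
from $v_1$-periodicity: see \cite{An} for the sphere at odd primes, and
\cite{BR} for the image-of-$J$ spectrum. We show that the upper bound gives the
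true order of growth:

\begin{thma}
There is a constant $c>0$ such that, for every sufficiently large $N$, at least
$cN$ of the stems $n\le N$ support a nonzero differential $d_r$ with $r\ge cN$ in
the mod $2$ Adams spectral sequence of the sphere. In particular,
$L(N)=\Theta(N)$.
\end{thma}

See Theorem \ref{tmain}. It follows that the unstable Adams spectral sequence of
the $N$-sphere has differentials of length proportional to $N$ (Corollary
\ref{cunst}). By contrast, the nilpotence theorem forces the Adams--Novikov
differentials in the first $N$ stems to have length $o(N)$ (see \S\ref{squoted}).

To find a long differential, one needs a class which survives for a long time,
and a reason why it cannot survive forever. Over a field, long survival comes
from Kudo's transgression theorem. Over the sphere, squares usually support short
differentials (see \cite[Ch.~VI]{BMMS}). We show that a single factor of the Hopf
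map $\eta$ removes the short differentials, on every $2^k$-th power:

\begin{thmb}
Let $B^\bullet$ be a cosimplicial $2$-local $\EE_2$-ring spectrum, and let
$y\in\pi_nB^0$, with $n$ even. If $y$ lifts to $\Tot_bB^\bullet$ for some
$b\ge1$, then $\eta\,y^q$ lifts to $\Tot_{bq-1}B^\bullet$ for every power
$q\ge2$ of $2$.
\end{thmb}

See Theorem \ref{tpower} and Remark \ref{rthmb}. The proof combines a universal
example, in the manner of Bousfield and Kan \cite{BK2}, with the map used by
Mahowald \cite{Mah} to construct the family $\eta_j$.

The reason for the failure to survive is algebraic. Filter $BP_*$ by the powers
of $(2,v_1,v_2,\dotsc)$. In the associated graded ring, $v_2^{12}$ can be
corrected to a primitive modulo $(2,v_1^7)$. In $BP_*$ itself, by a theorem of
Miller, Ravenel and Wilson \cite{MRW}, one cannot do better than $(2,v_1^6)$.
Taking $q$-th powers turns this discrepancy into a gap of size $q$. The relation
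between this filtration and Adams differentials goes back to Novikov and Miller
(see \cite{Mi}, and compare \cite{GWX}). Here we transport the gap to the Adams
spectral sequence by a bifiltered form of Theorem B, applied to one of Burklund's
quotient rings \cite{Bu}, followed by the nilpotence theorem.

\begin{mysubsection}{Scope}
The proof specifies the stems of the long differentials, and their sources'
filtrations up to an error $o(N)$, but does not name the classes involved. It
gives $c=2^{-37}$; we have made no attempt to improve this. We do not treat odd
primes: Section \ref{calg} uses the fact that inversion in a formal group is a
strict automorphism in characteristic $2$.
\end{mysubsection}

\begin{mysubsection}{Notation and conventions}
Spectra are $2$-local, $S$ is the sphere, and $\otimes$ is the smash product. We
write $X_{\ge k}$ and $X_{\le k}$ for Postnikov truncations, applied levelwise to
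diagrams, and call $X$ \emph{$k$-connective} if $X=X_{\ge k}$. The partial
totalization $\Tot_s$ lowers connectivity by at most $s$. We omit $2$-adic
completion from the notation for homotopy groups. Connecting homomorphisms are
only specified up to sign.
\end{mysubsection}

\begin{mysubsection}{Outline}
Section \ref{cback} recalls the filtered spectrum underlying the Adams spectral
sequence, and states three results from the literature. Section \ref{cpow} proves
Theorem B. Section \ref{calg} contains the algebra. The long-lived classes are
constructed in Section \ref{ccon}, and Theorem A is deduced in Section
\ref{cdiff}.
\end{mysubsection}

\section{Background on filtered spectra}
\label{cback}

\begin{mysubsection}{Filtered and bifiltered spectra}
A \emph{filtered spectrum} $X$ is a sequence of maps $\tau\colon X^{f+1}\to X^f$
($f\in\ZZ$), so that $(X/\tau^r)^f=X^f/X^{f+r}$. A \emph{bifiltered spectrum} has
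terms $X^{w,f}$, and a second structure map $\lambda\colon X^{w+1,f}\to X^{w,f}$.
Both $\infty$-categories are symmetric monoidal under Day convolution. For
$\varphi\in\ZZ^2$, let $S^{n,\varphi}$ be the bifiltered spectrum corepresenting
$\pi_nX^\varphi$; the unit is $\one=S^{0,(0,0)}$.

The bifiltered spectrum $T_r:=\one/(\lambda^r,\tau^r)$ is $S$ for $-r<w,f\le0$,
and zero elsewhere. The $T_r$ form a tower of commutative algebras. The functor
$\gr X=X\otimes T_1$ to bigraded spectra is symmetric monoidal and preserves
colimits.
\end{mysubsection}

\begin{mysubsection}{The Adams filtration}
\label{sgamma}
For a spectrum $X$, put
$$
\Gamma^fX~:=~\Tot\big((H\FF_2^{\otimes\bullet+1}\otimes X)_{\ge f}\big)~,
\qquad\qquad\bS~:=~\Gamma S~.
$$
Then $\Gamma$ is a lax symmetric monoidal functor to filtered spectra. This is the
filtered model for the synthetic spectra of \cite{P} (see \cite{GIKR} and
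\cite[Appendix C]{BHS2}). For bounded below spectra of finite type it has the
following standard properties (see also \cite[\S 9]{BHS1}):
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\Gamma X$ is complete, and its spectral sequence is the Adams spectral
sequence of $X$: we have $\pi_n(\Gamma X/\tau)^f=E_2^{f-n,f}(X)$, and $d_k$
raises $f$ by $k-1$. In particular, if $X$ is $k$-connective, so is each term of
$\Gamma X/\tau^r$.
\item $\Gamma^f\Sigma X=\Sigma\Gamma^{f-1}X$. If a cofiber sequence
$X\to Y\to Z$ is short exact in mod $2$ homology, then $\Gamma$ preserves it, and
$\Gamma(\Sigma^{-1}Z\to X)$ is $\tau$ times the resulting connecting map.
\end{enumerate}
We write $\two\in\pi_0\bS^1$ for the lift of $2$.
\end{mysubsection}

\begin{lemma}\label{llift}
Let $1\le i\le r$, and suppose that the Adams differentials $d_k$ of the sphere
vanish on the $n$-stem for all $k>r-i+1$. Then for each
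$x\in\pi_n(\bS^f/\bS^{f+r})$, the image of $x$ in $\pi_n(\bS^f/\bS^{f+i})$ lifts
to $\pi_n\bS^f$.
\end{lemma}

\begin{proof}
The image of $x$ in $\pi_n(\bS^f/\bS^{f+1})$ is a cycle for $d_2,\dotsc,d_r$, and
hence for all differentials. Since $\bS$ is complete and the groups $E_2^{s,t}$
are finite, this image lifts to $x_0\in\pi_n\bS^f$. If $i>1$, then $x-x_0$ comes
from $\pi_n(\bS^{f+1}/\bS^{f+r})$, and we conclude by induction on $i$.
\end{proof}

\begin{mysubsection}{Three known results}
\label{squoted}

(1) \emph{Nilpotence.} Let $J$ be the fiber of $S\to MU$. There is a function
$M(k)=o(k)$ such that $J^{\otimes M(k)}\to S$ is null on the $k$-skeleton. This is
Hopkins and Smith's form of the nilpotence theorem of \cite{DHS}; see
\cite[Theorem 3.30]{Mat}. Since $J$ is connective, the map
$J^{\otimes(M(k)+s)}\to J^{\otimes s}$ is then null on the $k$-skeleton for every
$s\ge0$. This also bounds the lengths of Adams--Novikov differentials.

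(2) \emph{The image of $J$} (see \cite{Ad2,DM} and \cite[\S 5.3]{R}). The image of
$J$ in $\pi_{8k-1}S$ is cyclic, of order the $2$-part of $16k$, and maps
isomorphically to $\Ext^{1,8k}_{BP_*BP}(BP_*,BP_*)$. Its elements of order $2^a$
have Adams filtration at least $4k-a+1$. The group
$\Ext^{1,8k+2}_{BP_*BP}(BP_*,BP_*)$ has order $2$, and its generator detects an
element $\mu_{8k+1}$ of Adams filtration $4k+1$.

(3) \emph{Quotient algebras} (\cite[Theorem 1.5]{Bu}). Let $x\colon I\to\one$ be
a map in a stably $\EE_m$-monoidal $\infty$-category, $m\ge2$, whose cofiber has a
right unital multiplication. Then $\one/x^{k+1}$ is an $\EE_k$-algebra for each
$k\le m$.
\end{mysubsection}

\begin{remark}\label{rsquare}
As Burklund notes, the hypothesis in (3) holds for squares of classes of even
degree. We recall why, since our classes also carry a filtration. Let $I$ be an
even suspension of a shift of $\one$. The symmetry of $I\otimes I$ is homotopic to
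the identity, so there is a homotopy $h\colon x\otimes1\simeq1\otimes x$ of maps
$I\otimes I\to I$. Composing with $x$ gives a class
$Q(x)\in[\Sigma I^{\otimes2},\one]$, which can be changed by any multiple of $x$
by changing $h$. If $Q(x)=0$, the identity of $I$ is a diagonal filler for the
square $x\otimes x$, so $x$ acts as zero on $\one/x$, and $\one/x$ has the required
multiplication. For $x^2$, we may take the homotopy to be a composite of four
copies of $h$. Then $Q(x^2)$ is a multiple of $x^2Q(x)$, and so can be made zero.
\end{remark}

\section{Powers in the spectral sequence of a cosimplicial ring}
\label{cpow}

In this section $n$ is even and $q\ge2$ is a power of $2$. We write
$D_qX=(\operatorname{Conf}_q(\mathbb{R}^2)_+\otimes X^{\otimes q})_{h\Sigma_q}$ for
the $\EE_2$ extended power. Applying $D_q$ to the pushout square which exhibits
$S^n$ as $\Sigma S^{n-1}$ gives a map
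$\sigma\colon\Sigma D_qS^{n-1}\to D_qS^n$. Let $\iota\in\pi_{qn}D_qS^n$ be the
bottom cell.

\begin{lemma}\label{lmah}
There is a class $\gamma\in\pi_{qn+1}\Sigma D_qS^{n-1}$ with
$\sigma\gamma=\eta\iota$.
\end{lemma}

\begin{proof}
By \cite{BP}, $D_qS^{n-1}$ is a suspension of a Brown--Gitler spectrum. It has a
single top cell, in dimension $qn-1$, which carries the class $Q_1\dotsm Q_1x$,
where $x$ is the fundamental class. Mahowald constructs a map
$S^{qn}\to D_qS^{n-1}$ whose projection to the top cell is $\eta$ (see
\cite{Mah} and \cite{HK}). We let $\gamma$ be its suspension.

By cellular approximation, $\sigma$ is the projection to the top cell, followed by
a multiple of $\iota$. The multiple is odd, because the homology suspension takes
$Q_1\dotsm Q_1x$ to the $q$-th power of the fundamental class of $S^n$.
\end{proof}

\begin{theorem}\label{tpower}
Let $B^\bullet$ be a cosimplicial $\EE_2$-algebra in bifiltered spectra, and let
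$y\in\pi_n(\Tot_bB^\bullet\otimes T_1)^\varphi$. Suppose that
$$
1\le k\le r\qquad\text{and}\qquad0~\le~s~<~bq-(b+1)(2r-2)~,
$$
and that the image of $y$ in $B^0\otimes T_1$ lifts to
$y'\in\pi_n(B^0\otimes T_{k+1})^\varphi$. Let $\bar y$ be the image of $y'$ in
$B^0\otimes T_k$. Then $\eta\,\bar y^q$ lifts to
$\pi_{qn+1}(\Tot_sB^\bullet\otimes T_r)^{q\varphi}$.
\end{theorem}

\begin{proof}
\emph{The universal example.} The functor $\Tot_b$ is corepresented by
$U=\Sigma^\infty_+\sk_b\Delta^\bullet$. Thus $y$ is a map
$$
P~:=~U\otimes T_1^\vee\otimes S^{n,\varphi}~\longrightarrow~B^\bullet
$$
of cosimplicial bifiltered spectra, where $T_1^\vee$ is the dual of $T_1$. The
maps $U\to S$ and $T_1^\vee\to\one$ give a map
$\varepsilon\colon P\to S^{n,\varphi}$ to a constant cosimplicial object. Let $K$
be its fiber. We have maps of arrows
$$
(S^{n-1,\varphi}\to0)~\longrightarrow~(K\to P)~\longrightarrow~
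(0\to S^{n,\varphi})~,
$$
whose composite is the suspension square. Applying $D_q$ and taking cofibers, we
obtain
\begin{myeq}\label{eqfact}
\Sigma D_qS^{n-1,\varphi}~\longrightarrow~D_qP/D_qK~\longrightarrow~
D_qS^{n,\varphi}~.
\end{myeq}%
Consider the exact functor $\Phi(X)=(\Tot_sX\otimes T_r)^{q\varphi}$. We have
$D_qS^{i,\varphi}=D_qS^i\otimes S^{0,q\varphi}$, so $\Phi$ takes the composite
\eqref{eqfact} to $\sigma$.

\emph{A connectivity estimate.} The fiber of $U\to S$ is levelwise
$b$-connective. Hence $\gr K$ is levelwise $(n+b)$-connective in bidegree
$\varphi$. It is $(n-i-j)$-connective in bidegree $\varphi+(i,j)$ for
$(i,j)=(1,0)$, $(0,1)$ and $(1,1)$, and zero in all other bidegrees. A summand of
$\gr D_qK=D_q\gr K$ in bidegree $q\varphi+(i,j)$ involves at least $q-i-j$ factors
from bidegree $\varphi$, so its connectivity is at least
$$
qn+bq-(b+1)(i+j)~.
$$
Now $\Phi(D_qK)$ has a finite filtration whose quotients are the $\Tot_s$ of
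these terms, for $0\le i,j<r$. By our assumption on $s$, it is
$(qn+1)$-connective. Therefore the image of $\gamma$ in
$\pi_{qn+1}\Phi(D_qP/D_qK)$ lifts to a class $\alpha\in\pi_{qn+1}\Phi(D_qP)$, and
by Lemma \ref{lmah}
\begin{myeq}\label{eqalpha}
(D_q\varepsilon)_*\alpha~=~\eta\iota~.
\end{myeq}%
We claim that the image of $\alpha$ under $D_qP\to D_qB^\bullet\to B^\bullet$ is
the required lift.

\emph{Identifying the class.} The two reduction maps
$T_{k+1}\to T_k\otimes T_1$, through the first and second factors, are homotopic.
Indeed, they agree on the unit, and $(T_k\otimes T_1)^{w,f}=0$ if $w\le-k-1$ or
$f\le-k-1$. Apply this to $y'$ and dualize $T_1$: we find that the composite
$P^0\to B^0\to B^0\otimes T_k$ is $\bar y\circ\varepsilon$. Since
$B^0\to B^0\otimes T_k$ is a map of $\EE_2$-algebras, \eqref{eqalpha} shows that
the image of $\alpha$ in $B^0\otimes T_k\otimes T_r$ is $\eta\,\bar y^q\otimes1$.
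The claim follows on applying the multiplication $T_k\otimes T_r\to T_k$.
\end{proof}

\begin{remark}\label{rthmb}
Theorem B is the case $r=k=1$ and $\varphi=(0,0)$, applied to
$B^\bullet\otimes\one$.
\end{remark}

\section{An obstruction in the cobar complex}
\label{calg}

\begin{mysubsection}{The filtration}
Let $C(V)$ be the cobar complex of a $BP_*BP$-comodule $V$, with differential
$\partial$, and put $C=C(BP_*)$. We filter these complexes by the powers $F^g$ of
the invariant ideal $(2,v_1,v_2,\dotsc)$, using Araki's generators. If $v_1$ is
inverted, $v_1^{-1}$ has filtration $-1$. We have
$\gr BP_*=\FF_2[\bv_0,\bv_1,\dotsc]$, where $\bv_0$ is the class of $2$, and
\begin{myeq}\label{eqetar}
\eta_R(\bv_n)~=~\sum_{i=0}^n\bv_i\,t_{n-i}^{2^i}\qquad(t_0=1)
\end{myeq}%
(see \cite[\S 4.4]{R}). Let $h\in H^1(C)$ be the class of $t_1$, which detects
$\eta$.
\end{mysubsection}

\begin{lemma}\label{lprim}
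\textup{(a)} The primitives in $\gr BP_*$ are $\FF_2[\bv_0]$, and those in
$\gr(v_1^{-1}BP_*/2)$ are $\FF_2[\bv_1^{\pm1}]$.

\textup{(b)} The element
$$
y_0~=~\bv_2^{12}+\bv_1^4\bv_2^6\bv_3^2+\bv_1^6\bv_2^3\bv_3^3+\bv_1^6\bv_2^5\bv_4~,
$$
of degree $72$ and filtration $12$, is primitive modulo $(\bv_0,\bv_1^7)$.
\end{lemma}

\begin{proof}
(a) Let $p$ be a primitive polynomial. Setting $\bv_i=0$ for $i>0$ in the equation
$\eta_R(p)=p$ gives $p(\bv_0,\bv_0t_1,\bv_0t_2,\dotsc)=p(\bv_0,0,0,\dotsc)$, so $p$
involves only $\bv_0$. In the second case the same argument gives
$p(\bv_1,\bv_1t_1^2,\bv_1t_2^2,\dotsc)=p(\bv_1,0,0,\dotsc)$.

(b) By \eqref{eqetar}, the coboundaries of the four terms modulo
$(\bv_0,\bv_1^7)$ are
\begin{align*}
&\bv_1^4\bv_2^8t_1^8~,\\
&\bv_1^4\bv_2^8t_1^8+
 \bv_1^6\,(\bv_2^6t_2^4+\bv_2^4\bv_3^2t_1^4+\bv_2^6t_1^{12})~,\\
&\bv_1^6\,(\bv_2^4\bv_3^2t_1^4+\bv_2^5\bv_3t_1^8+\bv_2^6t_1^{12})~,\\
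&\bv_1^6\,(\bv_2^5\bv_3t_1^8+\bv_2^6t_2^4)~,
\end{align*}
and these sum to zero.
\end{proof}

\begin{mysubsection}{Two chromatic computations}
\label{smrw}
We need the following facts (see \cite[\S\S 3 and 5]{MRW} or \cite[\S 5.2]{R}).

(1) $H^1(C(v_1^{-1}BP_*/2))$ is finitely generated over $\FF_2[v_1^{\pm1}]$.

(2) There are elements $x_k\in v_2^{-1}BP_*$, congruent to $v_2^{2^k}$ modulo
$(2,v_1)$, such that the primitives of $v_2^{-1}BP_*/(2,v_1^\infty)$ have a basis
consisting of the $1/v_1^i$ ($i\ge1$) and the $x_k^s/v_1^i$, for $k\ge0$, $s$ odd,
and $1\le i\le a_k$. Here $a_0=1$, $a_1=2$, and $a_k=3\cdot2^{k-1}$ for $k\ge2$.

Let $X$ be a nonzero primitive of positive degree. The basis elements in a given
degree have distinct values of $i$. Hence, if we set $v_3=v_4=\dotsb=0$ in $X$, the
term with the highest pole in $v_1$ has the form $v_2^{s2^k}/v_1^i$, with $s$ odd
and $i\le a_k$.
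\end{mysubsection}

The next lemma will let us cancel factors of $\eta$.

\begin{lemma}\label{lkappa}
There is a $v_1$-linear chain map $\kappa\colon C^s(BP_*/2)\to C^{s-2}(BP_*/2)$
which preserves the filtration and the internal degree, and such that
$\kappa(xh^2)=v_1^2x$ in $H^*(C(BP_*/(2,v_1^e)))$, for every $e\ge1$ and every
primitive $x\in BP_*/(2,v_1^e)$.
\end{lemma}

\begin{proof}
The cosimplicial ring $C^\bullet(BP_*/2)$ represents the nerve of the groupoid
$\mathcal{G}$ of $2$-typical formal group laws over $\FF_2$-algebras and their
strict isomorphisms. The series $[-1](z)=z+v_1z^2+\dotsb$ is a strict involution
which commutes with all isomorphisms. Hence $(g,i)\mapsto g\circ[-1]^i$ is a functor
$\mathcal{G}\times B(\ZZ/2)\to\mathcal{G}$, which is the identity on objects. It
induces a levelwise $BP_*$-linear map of graded cosimplicial rings
$$
C^\bullet(BP_*/2)~\longrightarrow~
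C^\bullet(BP_*/2)\otimes C^\bullet(\ZZ/2;\FF_2)~.
$$
Let $\kappa$ be its composite with the Eilenberg--Zilber map, followed by
evaluation on a cycle which generates $H_2(\ZZ/2;\FF_2)$. Write
$H^*(\ZZ/2;\FF_2)=\FF_2[\omega]$. The induced ring map in cohomology fixes
primitives and sends $h$ to $h+v_1\omega$, since the coefficient $t_1$ of $z^2$ is
additive under composition. So it sends $xh^2$ to $xh^2+v_1^2x\,\omega^2$.
\end{proof}

Now fix $a\ge2$ and a positive multiple $e$ of $2^a$, and let $j$ be a positive
multiple of $e$. Then $v_1^e$ and $v_1^j$ are primitive modulo $2^{a+1}$. Since
$\bv_0^a,\bv_1^j$ is a regular sequence, we have connecting homomorphisms
\begin{align*}
\delta_1\colon~&H^1\big(C(BP_*/(2^a,v_1^j))/F^{m+a+3}\big)~\longrightarrow~
 H^2\big(C(BP_*/2^a)/F^{m-j+a+3}\big)~,\\
\delta_0\colon~&H^2\big(C(BP_*/2^a)/F^{m-j+a+3}\big)~\longrightarrow~
 H^3\big(C/F^{m-j+3}\big)~.
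\end{align*}

\begin{prop}\label{pobs}
Let $m=3\cdot2^k$, with $k$ sufficiently large in terms of $a$ and $e$, and suppose
that $m/2+2<j\le m$. Let $\xi$ be a class of internal degree $6m+4$ in the source of
$\delta_1$, whose reduction modulo $v_1^e$ is $2^{a-1}v_1v_2^mh$. Then
$\delta_0\delta_1\xi$ is not in the image of $H^3(C)$.
\end{prop}

\begin{proof}
Suppose that it is. Put $g=m-j+3$ and $t=3m+2-j$, so that $\delta_0\delta_1\xi$ has
internal degree $2t$. For large $k$, the element $v_2^m$ is primitive modulo
$(2^{a+1},v_1^e)$.

\emph{Reduction to the $1$-line.} Let $\beta$ be the connecting homomorphism for
the coefficient sequence $\ZZ/2\to\ZZ/2^{a+1}\to\ZZ/2^a$. It is the reduction of
$\delta_0$ modulo $2$, and it commutes with $\delta_1$. Since
$\eta_R(v_1)=v_1-2t_1$, the class
$$
\beta\xi~\in~H^2\big(C(BP_*/(2,v_1^j))/F^{m+3}\big)
$$
reduces to $v_2^mh^2$ modulo $v_1^e$. By Lemma \ref{lkappa}, $\kappa\beta\xi$ is
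represented by an element $Y\in BP_*/2$ of degree $6m+4$, with
\begin{myeq}\label{eqY}
Y~\equiv~v_1^2v_2^m\qquad\text{modulo}\quad(v_1^e)+F^{m+3}~.
\end{myeq}%
Moreover $\delta_1\kappa\beta\xi=\kappa\beta\delta_1\xi$, so by our assumption this
class is represented by a cocycle $Z\in C^1(BP_*/2)$. After changing $Y$ by a
multiple of $v_1^j$, we therefore have $Z\equiv\partial(v_1^{-j}Y)$ modulo $F^g$ in
$C(v_1^{-1}BP_*/2)$.

\emph{Reduction to the $0$-line.} By \S\ref{smrw}(1) we can write
$Z=\partial X+v_1^tZ_0$, where $X\in v_1^{-1}BP_*/2$ and $Z_0$ belongs to a fixed
finite set of cocycles of internal degree $0$. We have $t>2m$ and $t-g=2m-1$. So
for large $k$, the cocycle $v_1^tZ_0$ has no denominators and lies in $F^g$. This
has two consequences. First, $X$ defines a primitive of $BP_*/(2,v_1^\infty)$.
Second, $\partial(X-v_1^{-j}Y)\in F^g$. If $X-v_1^{-j}Y$ were not in $F^g$, its
leading term would be primitive, and so equal to $\bv_1^t$ by Lemma
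\ref{lprim}(a). This is impossible, since $t\ge g$. Thus
$$
X~\equiv~v_1^{-j}Y\qquad\text{modulo}\quad F^g~.
$$

Now set $v_3=v_4=\dotsb=0$. The remaining monomials of degree $2t$ are the
$v_1^{2-j+3i}v_2^{m-i}$, and such a monomial lies in $F^g$ exactly when $i>0$.
Those with $i<0$ do not occur in $v_1^{-j}Y$, because $Y$ is a polynomial. The one
with $i=0$ does occur, by \eqref{eqY}. Hence the term of $X$ with the highest pole
is $v_2^m/v_1^{j-2}$. By \S\ref{smrw}, $j-2\le a_k=m/2$, which is a contradiction.
\end{proof}

\section{Constructing long-lived classes}
\label{ccon}

We now realize a class $\xi$ as in Proposition \ref{pobs} in homotopy, to a
precision which is linear in $m$. From here on we fix
$$
a=10~,\qquad e=2^{13}~,\qquad b=7\cdot2^{10}-1~,\qquad m_0=12\cdot2^{10}e~.
$$

\begin{construction}\label{conmoore}
By \S\ref{squoted}(3) and Remark \ref{rsquare}, $R_0:=\bS/\two^a$ is an
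$\EE_4$-algebra in $\bS$-modules. We choose two of its homotopy classes.

The lift of $\eta$ to $\pi_1\bS^2$ is annihilated by $\two$, so it is the boundary
of a class $u\in\pi_2R_0^{a+2}$. The Hurewicz image of $u$ in $MU_2/2^a$ is a
primitive with boundary $h$, so it is $2^{a-1}v_1$.

Put $e_0=e/8$. By \S\ref{squoted}(2), an element of order $2^a$ in the image of $J$
in stem $2e_0-1$ lifts to $\pi_{2e_0-1}\bS^{3e_0-a}$. The lift is annihilated by
$\two^a$, because the Adams $E_2$-term vanishes in this stem above filtration $e_0$
(see \cite{Ad1}). So it is the boundary of a class
$v'\in\pi_{2e_0}R_0^{3e_0}$. The primitives in $MU_{2e_0}/2^a$ form a cyclic group of
order $2^a$, generated by $v_1^{e_0}$, and the Hurewicz image of $v'$ has a boundary
of order $2^a$. After multiplying $v'$ by a unit, we may thus assume that this
image is $v_1^{e_0}$. Set $v=(v')^8$.
\end{construction}

\begin{construction}\label{conbi}
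For an $\bS$-module $X$, define a cosimplicial bifiltered spectrum by
$$
W^\bullet(X)^{w,f}~:=~\big((\Gamma(\MUb)\otimes_\bS X)^f\big)_{\ge2w}~.
$$
Here $\tau$ records the Adams spectral sequence, and $\lambda$ the Adams--Novikov
spectral sequence (compare \cite{GIKR,BJM}). The functor $W^\bullet$ is lax
symmetric monoidal. Put
$$
\bB~:=~\Tot W^\bullet(\bS)\qquad\text{and}\qquad R~:=~\Tot W^\bullet(R_0)~.
$$
Then $R$ is an $\EE_4$-algebra. The natural maps $(R_0^f)_{\ge2w}\to R^{w,f}$ give
classes $u\in\pi_2R^{1,a+2}$, $v'\in\pi_{2e_0}R^{e_0,3e_0}$ and
$v\in\pi_{2e}R^{e,3e}$.

Applying \S\ref{squoted}(3) to $(v')^2$ makes $A:=R/v$ an $\EE_3$-algebra in
$R$-modules. Its Amitsur complex $B^\bullet:=A^{\otimes_R\bullet+1}$ is therefore a
cosimplicial $\EE_2$-algebra, and its $\Tot$ tower is given by
\begin{myeq}\label{eqtot}
\Tot_{l-1}B^\bullet~\simeq~R/v^l~.
\end{myeq}%
This is the usual computation of a partial totalization as the limit of a
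punctured cube (see \cite[Proposition 2.14]{MNN}).
\end{construction}

\begin{mysubsection}{Reduction modulo $\lambda$}
\label{sred}
The Adams spectral sequence of each $MU^{\otimes(k+1)}$ collapses, and its Adams
filtration is by the powers of $(2,v_1,v_2,\dotsc)$. Quillen's idempotent makes
$\pi_*\MUb$ equivalent to $C$ as a filtered cosimplicial ring, and we use the latter
notation for both. Thus $\pi_{2i}\Gamma^f(\MUb)=F^{f-2i}C_{2i}$, where the subscript
is the internal degree, and the odd homotopy groups vanish.

The sequence $\bv_0^a,\bv_1^{el}$ is regular. Hence $R=\bB/\two^a$, and the cofiber
sequences defining $R$ and $R/v^l$ are totalizations of sequences which are
levelwise short exact on homotopy. It follows that, for $X=\bB$, $R$ or $R/v^l$,
\begin{myeq}\label{eqmod}
\pi_n\big(X/(\lambda,\tau^k)\big)^{w,f}~=~
H^{2w-n}\big(F^{f-2w}C(V)/F^{f-2w+k}\big)_{2w}~,
\end{myeq}%
with $V=BP_*$, $BP_*/2^a$ or $BP_*/(2^a,v_1^{el})$, respectively. The boundary maps
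of the two cofiber sequences induce $\delta_0$ and $\delta_1$ on these groups.

The actions of $\bB$ and $R$ on \eqref{eqmod} are the algebraic ones. So is the
product of $A$ on the groups $H^0$. Indeed, these groups are detected in
$W^0(R_0)\otimes_RA$, whose homotopy ring is a quotient of that of $W^0(R_0)$.
\end{mysubsection}

\begin{prop}\label{pclass}
Let $q\ge2^9$ be a power of $2$, and let $l$ be an integer with
$12\cdot2^9q<l\le13\cdot2^9q$. Put
\begin{gather*}
r=q/64~,\qquad m=m_0q~,\qquad j=el~,\\
t=3m+2-j~,\qquad f=7m+2-3j~,\qquad n=2t-3~.
\end{gather*}
If $q$ is sufficiently large, there is a class
$z\in\pi_n(\bB/(\lambda^{r-1},\tau^r))^{t,f}$ whose image in $H^3(C/F^{f-2t+5})$,
under \eqref{eqmod}, does not lift to $H^3(C)$.
\end{prop}

\begin{proof}
By Lemma \ref{lprim}(b), the $(2^{10}e)$-th power of $y_0$ is primitive modulo
$(\bv_0^a,\bv_1^{e(b+1)})$. By \eqref{eqtot} and \eqref{eqmod}, it defines a class
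$$
y~\in~\pi_{6m_0}(\Tot_bB^\bullet\otimes T_1)^{3m_0,7m_0}~.
$$
The element $x=\bv_2^e$ is primitive modulo $(\bv_0^a,\bv_1^e)$, and the image of
$y$ in $A/(\lambda,\tau)$ is $(x^{1024})^{12}$.

The $\lambda$-Bockstein spectral sequence of $A/\tau$ is a spectral sequence of
commutative $\FF_2$-algebras, since $2=\tau\two$. Hence $x^{32}$ lifts to
$A/(\lambda^6,\tau)$. In the same way, the $32$nd power of this lift lifts to
$A/(\lambda^6,\tau^6)$. So $y$ satisfies the lifting hypothesis of Theorem
\ref{tpower} with $k=5$. Furthermore
$$
bq-(b+1)(2r-2)~>~(7167-224)\,q~>~13\cdot2^9q~\ge~l~.
$$
The theorem therefore provides a lift of $\eta\,\bar y^q$ from $A\otimes T_5$ to
$R/v^l\otimes T_r$. Multiplying it by $u$, we obtain a class
$$
\alpha~\in~\pi_{2w+1}\big(R/(v^l,\lambda^r,\tau^r)\big)^{w,\,7m+a+2}~,
\qquad w=3m+1~,
$$
which reduces to $\eta\,u\,\bar y^q$ in $A\otimes T_5$.

The groups \eqref{eqmod} vanish in degrees above $2w$. Hence
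$\alpha=\lambda\alpha'$ for a unique class
$$
\alpha'~\in~\pi_{2w+1}\big(R/(v^l,\lambda^{r-1},\tau^r)\big)^{w+1,\,7m+a+2}~.
$$
Likewise $\eta=\lambda\eta'$, where $\eta'\in\pi_1\bB^{1,0}$ reduces to $h$ modulo
$\lambda$. By the same uniqueness, $\alpha'$ reduces to $\eta'u\,\bar y^q$ in
$A/(\lambda^4,\tau^5)$.

Reducing $\alpha'$ modulo $(\lambda,\tau^5)$ gives a class in the first cohomology of
the complex $F^{m+a-2}C(BP_*/(2^a,v_1^j))/F^{m+a+3}$, in internal degree $6m+4$. Let
$\xi$ be its image in the source of $\delta_1$. Modulo $\lambda$, the class $\bar y$
is $v_2^{m_0}$ plus an element of $F^{m_0+1}$. Since $\binom qi$ is divisible by
$2^5$ for $1\le i\le4$, we get $\bar y^q\equiv v_2^m$ modulo $F^{m+5}$. Thus $\xi$
reduces to $2^{a-1}v_1v_2^mh$ modulo $v_1^e$.

Let $z$ be the image of $\alpha'$ under the boundary maps for $v^l$ and $\two^a$.
These lower the degree by $2j+2$ and the bifiltration by $(j,3j+a)$, so $z$ lies in
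the stated group. Its image in $H^3(C/F^{f-2t+5})=H^3(C/F^{m-j+3})$ is
$\delta_0\delta_1\xi$. Finally, $m$ is three times a power of $2$, and
$m/2+e\le j\le13m/24$. So Proposition \ref{pobs} applies.
\end{proof}

\section{Differentials in the Adams spectral sequence}
\label{cdiff}

The class $z$ is only defined modulo a power of $\lambda$. The nilpotence theorem
removes this restriction, at the cost of a sublinear power of $\tau$.

\begin{prop}\label{pdiff}
Let $n=2t-3$ be positive and congruent to $1$ modulo $8$, and let $M=M(n+2)$ be as
in \textup{\S\ref{squoted}(1)}. Suppose that $r\ge M+5$ and $f-n+5\le(n+1)/2$. Let
$z\in\pi_n(\bB/(\lambda^{r-1},\tau^r))^{t,f}$ be a class whose image in
$H^3(C/F^{f-2t+5})$ does not lift to $H^3(C)$. Then the $n$-stem supports a nonzero
Adams differential $d_k$ with $k>r-M-4$.
\end{prop}

\begin{proof}
\emph{Step 1: passing to a partial totalization.} Put
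$G^\bullet=(\Gamma(\MUb)/\tau^r)^f$. By definition, $z$ is a class in the
totalization of $(G^\bullet_{\ge2t})_{\le2t+2r-4}$. For $s\le2r$, the fiber of
$\Tot_sG^\bullet\to\Tot_sG^\bullet_{\le2t+2r-4}$ is $(n+1)$-connective. So $z$
determines compatible classes $z_s\in\pi_n\Tot_sG^\bullet$ for all $s\le2r$.

\emph{Step 2: passing to the sphere.} The unit of $MU$ is injective in mod $2$
homology. By \S\ref{sgamma}(b) and the punctured cube formula for $\Tot_s$, there
are cofiber sequences
$$
\Gamma^{f-s-1}(J^{\otimes(s+1)})~\longrightarrow~\bS^f~\longrightarrow~
\Tot_s\Gamma^f(\MUb)~.
$$
Moreover, $\tau$ times the map of fibers from stage $s$ to stage $s-1$ is
$\Gamma(J^{\otimes(s+1)}\to J^{\otimes s})$. Hence the obstruction to lifting
$\tau^Mz_4$ to $\bS/\tau^r$ is the image of the boundary of $z_{M+4}$ under the map
$$
\pi_{n-1}\big(\Gamma(J^{\otimes(M+5)})/\tau^r\big)^{f-M-5}~\longrightarrow~
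\pi_{n-1}\big(\Gamma(J^{\otimes5})/\tau^r\big)^{f-M-5}
$$
induced by $J^{\otimes(M+5)}\to J^{\otimes5}$. The cells of $J^{\otimes(M+5)}$ all
have the same parity. So by \S\ref{sgamma}, every class in the source comes from
the $(n+2)$-skeleton, and the map is zero by \S\ref{squoted}(1). Thus $\tau^Mz_4$
lifts to a class
$$
x~\in~\pi_n(\bS^{f-M}/\bS^{f-M+r})~.
$$

\emph{Step 3: the class $x$ does not survive.} Suppose that $d_k$ vanishes on the
$n$-stem for all $k>r-M-4$. By Lemma \ref{llift} with $i=M+5$, the image of $x$ in
$\pi_n(\bS^{f-M}/\bS^{f+5})$ lifts to $x'\in\pi_n\bS^{f-M}$. Put
$$
X^\bullet~=~\Gamma^{f-M}(\MUb)\qquad\text{and}\qquad
\bar X^\bullet~=~X^\bullet/\Gamma^{f+5}(\MUb)~.
$$
Both have homotopy in even degrees only. So we have an exact sequence
$$
H^0(\pi_{2t-2}X^\bullet)\to H^3(\pi_{2t}X^\bullet)\to
\pi_n\Tot X^\bullet_{\le2t}\to H^1(\pi_{2t-2}X^\bullet)~,
$$
which maps to the analogous sequence for $\bar X^\bullet$.

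By Lemma \ref{lprim}(a), the group $H^1(\pi_{2t-2}X^\bullet)$ injects into
$H^1(C)_{n+1}$. By \S\ref{squoted}(2), the latter is generated by the class
detecting $\mu_n$. Since $\mu_n$ has Adams filtration $(n+1)/2$, it lifts to
$\pi_n\bS^{f+5}$. Adding this lift to $x'$ if necessary, we may assume that the image
of $x'$ in $\pi_n\Tot X^\bullet_{\le2t}$ comes from a class
$\zeta\in H^3(\pi_{2t}X^\bullet)$.

We have $\pi_n\Tot\bar X^\bullet_{\le2t}=\pi_n\Tot_4\bar X^\bullet_{\le2t}$. By the
construction of $x$, the image of $x'$ in this group is therefore that of the class
$\bar z\in H^3(\pi_{2t}\bar X^\bullet)$ defined by $z$ modulo $\lambda$. By Lemma
\ref{lprim}(a) again, $H^0(\pi_{2t-2}\bar X^\bullet)=0$, so $\zeta$ maps to $\bar z$.
Since $\pi_{2t}X^\bullet$ is a subcomplex of $C$, the image of $\bar z$ in
$H^3(C/F^{f-2t+5})$ then lifts to $H^3(C)$, contrary to hypothesis.
\end{proof}

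\begin{theorem}\label{tmain}
For every sufficiently large $N$, at least $2^{-21}N$ of the stems $n\le N$ support
a nonzero differential of length at least $2^{-37}N$ in the mod $2$ Adams spectral
sequence of the sphere.
\end{theorem}

\begin{proof}
Choose the power $q$ of $2$ so that $m=m_0q=3\cdot2^{25}q$ satisfies
$5m\le N<10m$. Then $q>2^{-30}N$. Proposition \ref{pclass} provides a class $z$ for
each of $2^9q$ values of $l$. These classes lie in the distinct stems $n=6m-2j+1$,
which are congruent to $1$ modulo $8$ and satisfy $4m<n<5m$.

We have $f-n=m-j+1<m/2$, so $f-n+5\le(n+1)/2$. Also $r=q/64$, while
$M(n+2)=o(q)$. Hence for large $N$, Proposition \ref{pdiff} gives a nonzero
differential in each of these stems, of length greater than $r-M(n+2)-4\ge q/128$.
\end{proof}

\begin{remark}
In Step 3, Lemma \ref{llift} only involves classes of Adams filtration between
$f-n-M$ and $f-n+4$. So the long differential in stem $n=6m-2j+1$ originates in
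filtration $m-j+o(n)$, which lies between $n/11$ and $n/9$.
\end{remark}

\begin{corollary}\label{cunst}
For every sufficiently large $N$, the mod $2$ unstable Adams spectral sequence of
the $N$-sphere \textup{(}see \cite{BK1}\textup{)} has a nonzero differential of
length at least $2^{-38}N$.
\end{corollary}

\begin{proof}
It agrees with the stable spectral sequence in stems at most $N-3$.
\end{proof}

\end{document}
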